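\documentclass[a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\I}{\mathsf{i}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}

\title[Heat traces and $\lambda_g$-integrals]{Heat trace formula for the $\lambda_g$-integrals of Landau--Ginzburg models in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a homogeneous semisimple cohomological field theory is mirror, in genus zero, to a function $W$ of two variables, then its intersection numbers with psi-classes and $\lambda_g$ are computed in all genera by the heat trace of the Weyl quantization of $W$. This determines all such numbers for Witten's $r$-spin class and for the $ADE$ theories, gives a closed one-point formula for the toric del Pezzo surfaces, and expresses every order of the Bohr--Sommerfeld rule for a polynomial potential through intersection numbers on the moduli spaces of curves.
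\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Omega_{g,n}\colon V^{\otimes n}\to H^*(\M_{g,n})$ be a cohomological field theory (CohFT), and let $\lambda_g$ be the top Chern class of the Hodge bundle. The \emph{$\lambda_g$-integrals} of $\Omega$ are the numbers
\begin{equation}\label{eq:integrals}
\int_{\M_{g,n}}\lambda_g\,\Omega_{g,n}(v_1,\dots,v_n)\prod_{j=1}^n\psi_j^{d_j}.
\end{equation}
For the trivial CohFT they were predicted by Getzler and Pandharipande~\cite{GP} and computed by Faber and Pandharipande~\cite{FP}. For $g=0$ they are the subject of classical mirror symmetry: if $\Omega$ has a Landau--Ginzburg mirror $W$, then they are encoded in the oscillatory integrals of $e^{W/z}$, see~\cite{Saito,GivToric}.

It has often been observed that the sum over genera behaves like a quantization. Okounkov's formula~\cite{Ok} for the $n$-point function of psi-classes is built from the heat kernel of the Airy operator. Alexandrov, Hern\'andez Iglesias, and Shadrin~\cite{AHS} matched it with Buryak's formula, after rewriting the latter as a sum over orderings of exponentiated $2\times2$ determinants. These are the phases produced by the Moyal product. The same product appears in the work of Buryak and Rossi~\cite{BR} on double ramification cycles, and in the work of Bousseau~\cite{Bou1,Bou2}, who quantized the mirrors of log Calabi--Yau surfaces by means of $\lambda_g$-integrals.

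In this paper we prove a general theorem of this kind. Suppose that $W$ depends on two variables $x,y$, and regard them as a position and a momentum. Then
\begin{center}
\emph{the passage from genus $0$ to all genera in~\eqref{eq:integrals} is the replacement of $e^{W/z}$ by $\exp_\star(W/z)$,}
\end{center}
where $\star$ is the Moyal product and the genus $g$ term has weight $(-\hbar^2)^g$. No toric structure is required, and the only hypothesis relating $\Omega$ to $W$ is mirror symmetry in genus zero at one point. The proof has three steps:
\begin{enumerate}
\item The Faber--Pandharipande formula is rewritten as a sum over the spectrum of an arbitrary function of the harmonic oscillator.
\item Near a nondegenerate critical point every quantum Hamiltonian is conjugate to such a function. This is the quantum Birkhoff normal form, see~\cite{Sj,CV}. It is here that the number of variables matters.
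\item Since $\lambda_g$ vanishes outside the locus of curves of compact type, the Givental--Teleman formula~\cite{GivQ,Tel} becomes a sum over trees, and it assembles the critical points linearly.
\end{enumerate}

The closest earlier results that we know concern toric and log geometry. Kennedy-Hunt, Shafi, and Urundolil Kumaran~\cite{KSU} related logarithmic $\lambda_g$-integrals with one descendant of the point class to quantum mirrors. Gr\"afnitz, Ruddat, Zaslow, and Zhou~\cite{GRZZ} deduced that, for a Fano surface, the one-point $\lambda_g$-integrals of the point class are the constant terms of the powers of the quantized potential. In the toric case this is one component of our Corollary~\ref{cor:toric}. On the spectral side, the Moyal form of the Bohr--Sommerfeld rule is developed in~\cite{CdV,Cargo}, and it is known that quantum periods are obtained from the classical ones by differential operators, see e.g.~\cite{MM}. For the simple singularities, Corollary~\ref{cor:wkb} identifies the coefficients of these operators as intersection numbers.

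Let us also state the limits of the result. It concerns the integrals with $\lambda_g$, and it gives no formula for the full higher genus potential. All series in $\hbar$ are formal.

\subsection{Organization of the paper} Section~\ref{sec:formulas} introduces the two sides of the formula and contains the statements of the results. Sections~\ref{sec:point} and~\ref{sec:local} carry out the first two steps above. Section~\ref{sec:global} carries out the third one and completes the proof of the main theorem. The corollaries are proved in Section~\ref{sec:applications}.

\section{The $J$-function and the heat trace}\label{sec:formulas}

Let $\Lambda\coloneqq\C[[\hbar,\epsilon]]$, where $\epsilon$ is a finite set of formal parameters, and let $\Lambda_+$ be the maximal ideal. We call a series \emph{small} if it vanishes modulo $\Lambda_+$.

\subsection{The $J$-function}
Let $\Omega$ be a CohFT with unit $\one$ on a finite-dimensional even space $V$ with metric $\eta$. Our conventions are those of~\cite{PPZ}. We denote dual bases by $e_\alpha,e^\alpha$, and summation over $\alpha$ is understood. A series $t\in V[[z]][[\hbar,\epsilon]]$ is \emph{admissible} if it is divisible by $z^2$ modulo $\Lambda_+$. For such $t$ we put
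\begin{equation}\label{eq:J}
J_\Omega(t)\coloneqq z\one+t(-z)+\sum_{2g-1+n>0}\frac{(-\hbar^2)^g}{n!}\,e^\alpha\int_{\M_{g,n+1}}\frac{\lambda_g\,\Omega_{g,n+1}\big(e_\alpha,t(\psi_1),\dots,t(\psi_n)\big)}{z-\psi_0}.
\end{equation}
For dimension reasons, only finitely many integrals contribute to each monomial in $\hbar,\epsilon$. Thus $J_\Omega(t)\in V((z))[[\hbar,\epsilon]]$, and $t$ is recovered from the nonnegative powers of $z$.

If $\Omega$ is homogeneous with Euler field $E$ and conformal dimension $\delta$, we write $\xi$ for the multiplication by $E$ in the Frobenius algebra $V$, and $\mu\coloneqq[E,\cdot\,]+1-\delta/2$ for the grading operator. We use the following two results.

\begin{theorem}[Faber--Pandharipande~\cite{FP}]\label{thm:FP}
Let $\sum_{g\geq0}b_gu^{2g}=\frac{u/2}{\sin(u/2)}$. Then
\[
\int_{\M_{g,n}}\lambda_g\prod_{j=1}^n\psi_j^{d_j}=b_g\binom{2g-3+n}{d_1,\dots,d_n}=b_g\int_{\M_{0,n+2g}}\prod_{j=1}^n\psi_j^{d_j}.
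\]
\end{theorem}

\begin{theorem}[Teleman~\cite{Tel}, see also~\cite{PPZ}]\label{thm:teleman}
Let $\Omega$ be a homogeneous CohFT with unit such that $\xi$ has distinct eigenvalues, and let $\omega$ be its degree zero part. Then $\Omega=R.\omega$, where $R(z)=1+R_1z+\cdots$ is the unique solution of
\begin{equation}\label{eq:Rrec}
[R_{m+1},\xi]=(m+\mu)R_m,\qquad m\geq0.
\end{equation}
It satisfies $R(z)R^*(-z)=1$.
\end{theorem}

The action $R.\omega$ is recalled in Section~\ref{sec:global}.

\subsection{Mirror symmetry in genus zero}
Let $\cO$ be one of the rings $\C[x,y]$, $\C[e^{\pm x},y]$, $\C[e^{\pm x},e^{\pm y}]$. Let $W_0\in\cO$ have exactly $N$ critical points $p_1,\dots,p_N$ on $\operatorname{Spec}\cO$, all nondegenerate, with distinct critical values $u_1,\dots,u_N$. Denote by $\Delta_i$ the Hessian determinant of $W_0$ at $p_i$ in the coordinates $x,y$. For $F,G\in\cO((z))$ we write $F\sim G$ if
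\[
F-G=(z\partial_x+\partial_xW_0)\,a+(z\partial_y+\partial_yW_0)\,b\qquad\text{for some }a,b\in\cO((z)).
\]
In other words, $(F-G)e^{W_0/z}dx\,dy$ is exact.

We say that a homogeneous CohFT $\Omega$ is \emph{mirror to $W_0$} if there is a linear map $\varphi\colon V\to\cO[[z]]$ with $\varphi(\one)=1$ and the following properties.
\begin{itemize}
\item[(M1)] Evaluation of $\varphi|_{z=0}$ at the critical points is an isomorphism of algebras $V\to\C^N$, and the idempotent $\pi_i$ corresponding to $p_i$ satisfies $\eta(\pi_i,\pi_i)=1/\Delta_i$.
\item[(M2)] For every $v\in V$ we have $(z^2\partial_z-W_0)\varphi(v)\sim\varphi\big(z(\mu+1)v-\xi v\big)$.
\end{itemize}
Here $\varphi$ is extended linearly over $\C((z))$. These are the usual genus zero conditions. The second one says that the oscillatory integrals solve Dubrovin's equation in $z$.

Every $F\in\cO((z))$ is equivalent to $\varphi(v)$ for some $v\in V((z))$. Indeed, by (M1) the leading coefficient of $F$ has the form $\varphi(v_0)|_{z=0}+a\,\partial_xW_0+b\,\partial_yW_0$. We replace the last two terms by $-z(\partial_xa+\partial_yb)$ and repeat. The series $v$ is unique by Lemma~\ref{lem:R} below, and we denote it by $[F]$.

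\subsection{The heat trace}
The Moyal product is
\[
F\star G\coloneqq\sum_{k\geq0}\frac1{k!}\Big(\frac{\I\hbar}2\Big)^k\,\Pi^k(F,G),\qquad
\Pi\coloneqq\partial_x\otimes\partial_y-\partial_y\otimes\partial_x,
\]
where $\Pi^k(F,G)$ is obtained from $\Pi^k(F\otimes G)$ by multiplying the two tensor factors. Let $W\in\cO[[\hbar,\epsilon]]$ be such that $W-W_0$ is small. Throughout the paper $\beta\coloneqq1/z$. Define $P_W$ by
\[
\exp_\star(\beta W)=P_W\,e^{\beta W_0}.
\]
It solves $\partial_\beta P=e^{-\beta W_0}\big(W\star(Pe^{\beta W_0})\big)-W_0P$ with $P|_{\beta=0}=1$. The operator on the right is small, and at each order in $\hbar,\epsilon$ it is polynomial in $\beta$. Hence $P_W\in\cO[\beta][[\hbar,\epsilon]]$, and we can define
\[
I_W\coloneqq z\,[P_W]\in V((z))[[\hbar,\epsilon]].
\]
The series $\exp_\star(\beta W)$ is the Weyl symbol of $e^{\beta\widehat W}$, and the integral of a symbol is $2\pi\hbar$ times the trace. So $I_W/z$ is the heat trace of $\widehat W$, expanded in the basis of the classical oscillatory integrals. Its computation involves only differentiation and division with remainder.

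\subsection{Main theorem}

\begin{theorem}\label{thm:main}
Let $\Omega$ be mirror to $W_0$, and let $W-W_0$ be small. Then
\[
I_W=J_\Omega(t),
\]
where the small series $t$ is defined by the condition that $z\one+t(-z)$ is the part of $I_W$ with nonnegative powers of $z$.
\end{theorem}

Our first application is to theories that are not semisimple. Let $W_0\in\C[x,y]$ be a weighted homogeneous simple singularity. Let $W_\tau$, $\tau\in V$, be its miniversal deformation, written in Saito's flat coordinates for the form $dx\,dy$, and put $\varphi_\tau(e_\alpha)\coloneqq\partial W_\tau/\partial\tau^\alpha$. Let $\Omega$ be a homogeneous CohFT whose genus zero part is this Frobenius manifold, and let $\Omega^\tau$ be its shift to $\tau$. One example is Witten's $r$-spin class $c^r$, normalized as in~\cite{PPZ}. For it
\begin{equation}\label{eq:rspin}
W_0=-x^r-\frac{y^2}{2r},\qquad\varphi_0(e_a)=x^a,\quad a=0,\dots,r-2 .
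\end{equation}
The examples of types $D$ and $E$ are constructed by Fan, Jarvis, and Ruan~\cite{FJR}.

\begin{corollary}\label{cor:ADE}
(1) The identity of Theorem~\ref{thm:main} holds for the pair $(\Omega^\tau,W_\tau)$ for every $\tau$, including $\tau=0$. Every small $t\in V[z][[\hbar,\epsilon]]$ arises from some $W$. Thus the identity determines all integrals~\eqref{eq:integrals}.

(2) For every $\tau$ we have
\begin{equation}\label{eq:onepoint}
[P_{W_\tau}]=\one+\sum_{g\geq1}\sum_{k\geq0}\frac{(-\hbar^2)^g}{z^{k+2}}\,e^\alpha\int_{\M_{g,1}}\lambda_g\,\psi^k\,\Omega^\tau_{g,1}(e_\alpha).
\end{equation}
\end{corollary}

Write $P_{W_\tau}=\sum_kP_kz^{-k}$, and choose a family of cycles on the smooth curves $W_\tau=\mathsf E$. The \emph{quantum period} $S(\mathsf E)$ is defined, up to a constant, by
\[
S'(\mathsf E)=\sum_k(-\partial_{\mathsf E})^k\oint P_k\,\frac{dx\,dy}{dW_\tau}.
\]
For a real potential well this is the function in the Bohr--Sommerfeld rule $S(\mathsf E)=2\pi\hbar(n+\frac12)$ to all orders, see~\cite{CdV,Cargo}.

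\begin{corollary}\label{cor:wkb}
We have
\[
S'(\mathsf E)=\oint\frac{dx\,dy}{dW_\tau}+\sum_{g\geq1}\sum_{k\geq0}(-\hbar^2)^g\left(\int_{\M_{g,1}}\lambda_g\,\psi^k\,\Omega^\tau_{g,1}(e_\alpha)\right)(-\partial_{\mathsf E})^{k+2}\oint\varphi_\tau(e^\alpha)\frac{dx\,dy}{dW_\tau}.
\]
\end{corollary}

After a translation of $x$ and a rescaling, the case~\eqref{eq:rspin} covers every Schr\"odinger operator with a polynomial potential of degree $r$.

Now let $X$ be a toric del Pezzo surface, with primitive ray generators $v_1,\dots,v_m\in\mathbb Z^2$ and toric divisors $D_1,\dots,D_m$. For $n\in\mathbb Z_{\geq0}^m$, consider all sequences $w_1,w_2,\dots$ of vectors that consist of $n_i$ copies of each $v_i$, and put
\[
\Phi(n)\coloneqq\text{the average of }\ \exp\Big(\frac{\I\hbar}2\sum_{j<k}\det(w_j,w_k)\Big)\ \text{ over these sequences.}
\]
The coefficient of each power of $\hbar$ is a polynomial in $n$ (Lemma~\ref{lem:Phi}), so we may substitute cohomology classes for the $n_i$. Let $\tau=\sum_iD_i\log a_i$ and $d_i=D_i\cdot d$. We use double brackets for the descendant Gromov--Witten invariants of $X$ at the point $\tau$, summed over all degrees.

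\begin{corollary}\label{cor:toric}
We have
\[
z+\tau+\sum_{g\geq0}(-\hbar^2)^g\Big\langle\!\!\Big\langle\frac{\lambda_g\,e_\alpha}{z-\psi}\Big\rangle\!\!\Big\rangle_{\!g}e^\alpha
=ze^{\tau/z}\sum_{d}\Phi\Big(d_1+\frac{D_1}z,\dots,d_m+\frac{D_m}z\Big)\prod_{i=1}^ma_i^{d_i}\frac{\prod_{c\leq0}(D_i+cz)}{\prod_{c\leq d_i}(D_i+cz)},
\]
where $d$ runs over the effective curve classes.
\end{corollary}

\section{The $\lambda_g$-formula revisited}\label{sec:point}

Fix $\Delta\neq0$ and put $\nu\coloneqq\hbar\sqrt\Delta$. For a scalar admissible series $s=\sum_ks_kz^k$ define
\[
J^\Delta(s)\coloneqq z+s(-z)+\sum_{2g-1+n>0}\frac{(-\nu^2)^g}{n!}\int_{\M_{g,n+1}}\frac{\lambda_g\prod_{j=1}^ns(\psi_j)}{z-\psi_0}.
\]
Let $h\in\Lambda[[q]]$ be equal to $q+O(q^2)$ modulo $\Lambda_+$. Define an admissible series $s$ and coefficients $c_k(\beta)$ by
\begin{equation}\label{eq:hs}
h^{-1}(u)=u-\sum_{k\geq0}s_k\frac{u^k}{k!},\qquad e^{\beta h(q)}=\sum_{k\geq0}c_k(\beta)\,q^ke^{\beta q}.
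\end{equation}

\begin{proposition}\label{prop:point}
We have
\begin{equation}\label{eq:point}
J^\Delta(s)=\sum_{k\geq0}c_k(\beta)\,\partial_\beta^k\,\frac{\nu}{2\sinh(\nu\beta/2)} .
\end{equation}
\end{proposition}

The sum converges $z$-adically at each order in $\hbar,\epsilon$, since at that order $\deg_\beta c_k\leq k/2+O(1)$. For $\beta<0<\nu$ we have $\nu/(2\sinh(\nu\beta/2))=-\nu\sum_{n\geq0}e^{\beta\nu(n+1/2)}$. So the right hand side of~\eqref{eq:point} is the formal expansion of the spectral sum $-\nu\sum_{n\geq0}e^{\beta h(\nu(n+1/2))}$.

\begin{proof}
Let $J^0(s)$ be the genus zero part of $J^\Delta(s)$. Define a formal integral by the rule $\int_{-\infty}^0q^ke^{\beta q}dq=\partial_\beta^k\beta^{-1}$, and put $K(s)\coloneqq\int_{-\infty}^0e^{\beta h(q)}dq$. We first check that $J^0=K$.

If $s_0=0$, then $h(0)=0$, and the substitution $u=h(q)$ gives
\[
K(s)=\int_{-\infty}^0e^{u/z}\Big(1-\sum_{k\geq1}s_k\frac{u^{k-1}}{(k-1)!}\Big)du=z+s(-z).
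\]
This equals $J^0(s)$, because all the integrals over $\M_{0,n+1}$ vanish for dimension reasons.

By~\eqref{eq:hs}, the derivative $\partial_{s_0}$ acts on $h$ as $\partial_q$. Hence $\partial_{s_0}K=e^{h(0)/z}$, where $h(0)$ is the small solution of $u=\sum_ks_ku^k/k!$. The genus zero string equation and topological recursion relation say that this solution is $\langle\!\langle\tau_0\tau_0\rangle\!\rangle_0$ and that $\langle\!\langle\tau_0\tau_k\rangle\!\rangle_0=u^{k+1}/(k+1)!$, see~\cite{Witten}. Thus $\partial_{s_0}J^0=e^{h(0)/z}$ as well, and $J^0=K$.

By Theorem~\ref{thm:FP},
\[
J^\Delta=\sum_{g\geq0}b_g(-\nu^2)^g\partial_{s_0}^{2g}J^0=\int_{-\infty}^0\frac{\nu\partial_q/2}{\sinh(\nu\partial_q/2)}\,e^{\beta h(q)}\,dq .
\]
The functional on the right sends $e^{\beta q}$ to $\nu/(2\sinh(\nu\beta/2))$. It therefore sends $q^ke^{\beta q}$ to the $k$-th derivative of this function in $\beta$, which proves~\eqref{eq:point}.
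\end{proof}

\section{The contribution of a critical point}\label{sec:local}

Let $Q(x,y)$ be a quadratic form with Hessian determinant $\Delta\neq0$. Give $x$ and $y$ weight $1$, and give $\beta$ weight $-2$. Let $\mathcal P_0\subset\C[[x,y,\beta]]$ consist of the series with finitely many terms of weight below any given bound, and let $\mathcal P\coloneqq\mathcal P_0[[\hbar,\epsilon]]$. Termwise Gaussian integration defines
\[
\Tr\colon\mathcal P\,e^{\beta Q}\to\C((z))[[\hbar,\epsilon]],\qquad
\Tr F\coloneqq\frac{\int F\,dx\,dy}{\int e^{\beta Q}dx\,dy},
\]
since a monomial of weight $w$ contributes a multiple of $z^{w/2}$. This functional vanishes on derivatives in $x$ and $y$. Its denominator is a constant multiple of $z$, so $z\Tr$ commutes with $\partial_\beta$.

In this section $W\in\Lambda[[x,y]]$ is any series that is equal, modulo $\Lambda_+$, to $Q$ plus terms of order at least three. The argument given for $P_W$ shows that $\exp_\star(\beta W)\in\mathcal Pe^{\beta Q}$. It also shows that each coefficient of $\Tr\exp_\star(\beta W)$ is a polynomial in finitely many coefficients of $W-Q$.

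\begin{proposition}\label{prop:local}
There is an admissible series $s$ such that $z\Tr\exp_\star(\beta W)=J^\Delta(s)$.
\end{proposition}

\subsection{Reduction to the normal form}
We grade $\Lambda[[x,y]]$ by $\deg x=\deg y=1$ and $\deg\hbar=\deg\epsilon=2$. The Moyal product respects this degree. The series $W$ is the sum of $Q$, a small constant, and terms of degree at least three. If $G$ is homogeneous of degree $k\geq3$, then $\delta_G\coloneqq(\I\hbar)^{-1}[G,\cdot\,]_\star$ is a derivation of $\star$ that raises the degree by $k-2$.

\begin{lemma}\label{lem:conj}
The series $\Tr\exp_\star(\beta W)$ does not change if $W$ is replaced by $e^{\delta_G}W$.
\end{lemma}

\begin{proof}
The series $W(\sigma)=e^{\sigma\delta_G}W$ satisfies the same assumptions as $W$, with the same $Q$, and its coefficients are polynomials in $\sigma$. For $F=\exp_\star(\beta W(\sigma))$ we have $\partial_\sigma F=\delta_GF$. For $j\geq1$ we have
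\[
\Pi^j(G,F)=\partial_x\,\Pi^{j-1}(G,\partial_yF)-\partial_y\,\Pi^{j-1}(G,\partial_xF).
\]
Hence $\Tr\delta_GF=0$, and $\Tr F$ is independent of $\sigma$.
\end{proof}

\begin{lemma}\label{lem:birkhoff}
There is a series $h=\sum_kh_kq^k\in\Lambda[[q]]$, equal to $q+O(q^2)$ modulo $\Lambda_+$, such that
\[
\Tr\exp_\star(\beta W)=\Tr\exp_\star\Big(\beta\sum_kh_kQ^{\star k}\Big).
\]
\end{lemma}

\begin{proof}
Since $Q$ is quadratic, $\delta_GQ$ is the Poisson bracket $\{G,Q\}$. In suitable linear coordinates $Q$ is a multiple of $xy$. So the operator $\{\cdot\,,Q\}$ on $\C[x,y]$ is diagonalizable, and its kernel is $\C[Q]$.

If $G$ has degree $k$, then $e^{\delta_G}$ leaves the terms of $W$ of degree less than $k$ unchanged and adds $\{G,Q\}$ in degree $k$. Choosing such $G$ successively for $k=3,4,\dots$, we bring $W$ into $\Lambda[[Q]]$. By Lemma~\ref{lem:conj} the trace is unchanged at every step. It is also unchanged in the limit, since each of its coefficients depends on finitely many coefficients of $W$.

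Finally, $Q^{\star k}$ has zero Poisson bracket with $Q$. So it is a polynomial in $Q$ and $\hbar$, homogeneous of degree $2k$ and equal to $Q^k$ at $\hbar=0$. Therefore every element of $\Lambda[[Q]]$ is a series in the $Q^{\star k}$, with the same coefficients modulo $\hbar$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}
Mehler's formula for the symbol of the heat kernel of the harmonic oscillator reads
\[
\exp_\star(\beta Q)=\frac1{\cosh(\nu\beta/2)}\exp\Big(\frac2\nu\tanh\Big(\frac{\nu\beta}2\Big)Q\Big).
\]
Gaussian integration gives $z\Tr\exp_\star(\beta Q)=\nu/(2\sinh(\nu\beta/2))$. Take $h$ from Lemma~\ref{lem:birkhoff}, and define $s$ and $c_k$ by~\eqref{eq:hs}. The powers $Q^{\star k}$ commute with each other, so
\[
\exp_\star\Big(\beta\sum_kh_kQ^{\star k}\Big)=\sum_kc_k(\beta)\,Q^{\star k}\star\exp_\star(\beta Q)=\sum_kc_k(\beta)\,\partial_\beta^k\exp_\star(\beta Q).
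\]
At each order in $\hbar,\epsilon$, the $k$-th term has weight at least $k-O(1)$, so we can apply $z\Tr$ term by term. The result is the right hand side of~\eqref{eq:point}, which equals $J^\Delta(s)$ by Proposition~\ref{prop:point}.\qed

\section{Assembling the critical points}\label{sec:global}

\subsection{The $R$-matrix}
We return to the setting of Theorem~\ref{thm:main}. Let $\Tr_i$ be the functional of Section~\ref{sec:local} in the coordinates centered at $p_i$. For $F\in\cO((z))$ put
\[
\langle F\rangle_i\coloneqq\Tr_i\big(Fe^{\beta(W_0-u_i)}\big),
\]
and define an operator $A(z)$ on $V((z))$ by $A(z)v\coloneqq\sum_i\langle\varphi(v)\rangle_i\,\pi_i$.

\begin{lemma}\label{lem:R}
The series $[F]$ is well defined, and $A(z)[F]=\sum_i\langle F\rangle_i\pi_i$. Moreover, $A(z)=R^{-1}(-z)$, where $R$ is as in Theorem~\ref{thm:teleman}.
\end{lemma}

\begin{proof}
For $F\in\cO$ we have $\langle F\rangle_i=F(p_i)+O(z)$. So $A=1+O(z)$ by (M1), and $A$ is invertible. Since $\Tr_i$ vanishes on derivatives, $\langle F\rangle_i$ depends only on the equivalence class of $F$. This proves the first statement.

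Condition (M2) at $z=0$ gives $\xi\pi_i=u_i\pi_i$, so $\xi$ has distinct eigenvalues. Since $z\Tr_i$ commutes with $\partial_z$, we have
\[
(z^2\partial_z+z-u_i)\langle F\rangle_i=\big\langle(z^2\partial_z-W_0)F\big\rangle_i .
\]
Taking $F=\varphi(v)$ and using (M2), we obtain $z^2A'=[\xi,A]+zA\mu$. For $R(z)\coloneqq A(-z)^{-1}$ this becomes $z^2R'=[R,\xi]-z\mu R$, which is the recursion~\eqref{eq:Rrec}.
\end{proof}

\subsection{The sum over trees}
The class $(R.\omega)_{g,n}$ is a sum over stable graphs, see~\cite{PPZ}. Each leg carries $R^{-1}(\psi)$, and each edge carries the bivector corresponding to the operator
\begin{equation}\label{eq:edge}
\frac{1-R^{-1}(\psi')R(-\psi'')}{\psi'+\psi''}.
\end{equation}
Each vertex carries $\omega$ with any number $k$ of additional insertions of $T(\psi)$, weighted by $1/k!$, where
\[
T(z)\coloneqq z\big(1-R^{-1}(z)\big)\one .
\]
The next lemma is the tree-level form of Givental's quantization formula~\cite{GivQ}. We include the argument to show that vertices of positive genus do not affect it.

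\begin{lemma}\label{lem:trees}
Let $\Omega=R.\omega$, and let $s-T$ be small. Then $R(-z)J_\omega(s)=J_\Omega(t)$ for a small series $t$.
\end{lemma}

\begin{proof}
Write $J_\omega(s)=z\one+s(-z)+Y_s(z)$, and let $\widetilde Y_s(z)$ be the part of $R(-z)Y_s(z)$ with negative powers of $z$. By definition, a vertex with one insertion $a(\psi)$ and arbitrarily many insertions of $s$, summed over all genera, gives $\Res_z\eta\big(a(z),Y_s(z)\big)dz$.

The class $\lambda_g$ vanishes on the stratum of every graph that is not a tree. On the stratum of a tree it restricts to $\prod_v\lambda_{g(v)}$. Hence, for small $t$, the sum in~\eqref{eq:J} is a sum over trees rooted at the marked point $0$, and the weight $(-\hbar^2)^g$ is distributed over the vertices.

Let $s$ denote the total insertion at a point of a vertex, other than the point that leads to the root. Such a point is an additional point, a leg, or the start of an edge to a subtree. By~\eqref{eq:edge},
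\begin{equation}\label{eq:fixed}
\begin{aligned}
s(z)&=T(z)+R^{-1}(z)t(z)+\Res_w\frac{1-R^{-1}(z)R(-w)}{z+w}\,Y_s(w)\,dw\\
&=T(z)+R^{-1}(z)t(z)-Y_s(-z)+R^{-1}(z)\widetilde Y_s(-z).
\end{aligned}
\end{equation}
The root leg carries $R^{-1}(\psi)$, and the adjoint of $R^{-1}(z)$ is $R(-z)$. So $J_\Omega(t)=z\one+t(-z)+\widetilde Y_s(z)$. Replacing $z$ by $-z$ in~\eqref{eq:fixed} and rearranging, we get $J_\omega(s)=R^{-1}(-z)J_\Omega(t)$.

It remains to see that every $s$ with $s-T$ small occurs. Since $T$ is divisible by $z^2$, the genus zero terms of $Y_s$ with at most one insertion of $s-T$ vanish for dimension reasons. The terms of positive genus are divisible by $\hbar^2$. Thus $Y_s$ is small, and $s\mapsto Y_s$ is a contraction in the $\Lambda_+$-adic topology. Given $s$, Equation~\eqref{eq:fixed} defines a small $t$, and for this $t$ the series $s$ is the only solution of~\eqref{eq:fixed} with $s-T$ small.
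\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By Lemma~\ref{lem:R} and Proposition~\ref{prop:local}, applied to $W-u_i$ at $p_i$, there are admissible series $s_i$ such that
\[
R^{-1}(-z)\,I_W=\sum_iz\langle P_W\rangle_i\,\pi_i=\sum_iz\Tr_i\exp_\star\big(\beta(W-u_i)\big)\,\pi_i=\sum_iJ^{\Delta_i}(s_i)\,\pi_i .
\]
We have $\omega_{g,n}(\pi_i,\dots,\pi_i)=\Delta_i^{g-1}$, the mixed components of $\omega$ vanish, and the vector dual to $\pi_i$ is $\Delta_i\pi_i$. So the last sum equals $J_\omega(s)$ with $s=\sum_is_i\pi_i$.

Modulo $\Lambda_+$ we have $I_W=z\one$. Hence $z\one+s(-z)=zR^{-1}(-z)\one$ modulo $\Lambda_+$, which means that $s-T$ is small. Lemma~\ref{lem:trees} now gives $I_W=J_\Omega(t)$ for a small $t$, and $t$ is read off from the nonnegative powers of $z$.\qed

\begin{remark}
Homogeneity and (M2) were used only to obtain $\Omega=R.\omega$ with $R^{-1}(-z)=A(z)$. The theorem holds for every CohFT that satisfies (M1) and has this form.
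\end{remark}

\section{Applications}\label{sec:applications}

\subsection{Proof of Corollary~\ref{cor:ADE}}
For generic $\tau$ the critical points of $W_\tau$ are nondegenerate and have distinct values. Condition (M1) for $\varphi_\tau$ is the definition of the Frobenius structure. The form $dx\,dy$ is primitive~\cite{Saito}, which means that
\[
(z\partial_{\tau^\alpha}+\partial_{\tau^\alpha}W_\tau)\varphi_\tau(v)\sim\varphi_\tau(e_\alpha\cdot v).
\]
Together with the weighted homogeneity of $W_\tau$ this gives (M2). So Theorem~\ref{thm:main} applies to $\Omega^\tau$ and $W=W_\tau+U$, for any small $U\in\C[x,y][[\hbar,\epsilon]]$.

Give $W_\tau$ and $z$ weight $1$. All coordinates $\tau^\alpha$ have positive weights, so the classes $\Omega^\tau_{g,n}$ are polynomial in $\tau$. The reduction that computes $[F]$ for a polynomial $F$ terminates, and its result is polynomial in $\tau$. Thus, at each order in $\hbar,\epsilon$, both sides of the identity are polynomial in $\tau$. Hence it holds for all $\tau$.

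We have $I_W=z\one+[U]$ up to terms that are at least quadratic in $U$ or divisible by $\hbar$. The map $\C[x,y]\to V[z]$, $U\mapsto[U]$, is surjective. Indeed, its image contains $V$, and it is closed under multiplication by $z$ because $z\,\partial_xa\sim-a\,\partial_xW_\tau$. So for a given $t$ we can solve for $U$ order by order in $\Lambda_+$. This proves (1).

Let $q_x,q_y$ be the weights of $x,y$, and give $\hbar$ the weight $q_x+q_y$. For a simple singularity $q_x+q_y>1/2$. The series $zP_{W_\tau}$ is homogeneous of weight $1$. It is even in $\hbar$, because changing the sign of $\hbar$ reverses the order of the factors in a Moyal product. So every term of $I_{W_\tau}$ that contains $\hbar$ has a negative power of $z$. Hence $t=0$ for $W=W_\tau$, and~\eqref{eq:onepoint} follows.\qed

\subsection{Proof of Corollary~\ref{cor:wkb}}
Consider the map $Fz^{-k}\mapsto(-\partial_{\mathsf E})^k\oint F\,dx\,dy/dW_\tau$, $k\geq0$. The Gelfand--Leray formula
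\[
\partial_{\mathsf E}\oint a\,dy=\oint\partial_xa\,\frac{dx\,dy}{dW_\tau}
\]
shows that it annihilates $z^{-k}(\partial_xa+z^{-1}a\,\partial_xW_\tau)$, and the same holds with $y$ in place of $x$. By the weight count above, only negative powers of $z$ occur in the reduction of $P_{W_\tau}-1$. So we may apply this map to~\eqref{eq:onepoint}, which gives the corollary.\qed

\subsubsection{An example}
For $W=-f(x)-y^2/(2r)$ the Wigner--Kirkwood expansion reads
\[
P_W\sim1-\frac{\hbar^2f''}{24rz^2}+\frac{\hbar^4}{5760r^2}\Big(\frac{7(f'')^2}{z^4}-\frac{5f''''}{z^3}\Big)+O(\hbar^6).
\]
Take $f=x^r$ with $r\geq4$, and use $rx^{2r-4}\sim(r-3)z\,x^{r-4}$. Equation~\eqref{eq:onepoint} gives
\[
\int_{\M_{1,1}}\lambda_1\,c^r_{1,1}(e_0)=\frac{r-1}{24},\qquad
\int_{\M_{2,1}}\lambda_2\,\psi\,c^r_{2,1}(e_2)=\frac{(r-1)(r-3)(2r+3)}{5760\,r}.
\]
For $r=4$ the second number is $11/7680$. One can check this independently. Mumford's expression for $\lambda_2$ as a sum of two boundary classes, with coefficients $1/240$ and $1/1152$, reduces the integral to genera $1$ and $0$. The topological recursion relations then give $\frac1{240}\cdot\frac1{12}+\frac1{1152}\cdot\frac54=\frac{11}{7680}$.

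\subsection{Proof of Corollary~\ref{cor:toric}}
Let $W=\sum_ia_ie^{v_i\cdot(x,y)}$ and $\theta_i\coloneqq a_i\partial_{a_i}$.

\begin{lemma}\label{lem:Phi}
The coefficient of each positive power of $\hbar$ in $\Phi(n)$ is a polynomial that lies in the ideal generated by the products $n_in_j$, $i\neq j$. We have $\exp_\star(\beta W)=\Phi(\theta)e^{\beta W}$.
\end{lemma}

\begin{proof}
Label the vectors $w_j$ in a fixed way, and order them by independent uniform times $\sigma_j\in[0,1]$. The coefficient of $\hbar^l$ is a multiple of the $l$-th moment of
\[
\sum_{j<k}\sgn(\sigma_k-\sigma_j)\det(w_j,w_k).
\]
Expand the $l$-th power, and group the terms by the coincidences among the indices and by the vectors $v_i$ that the indices carry. The number of terms in each group is a multiple of a product of falling factorials of the $n_i$. For $l>0$, a nonzero term involves at least two different $v_i$. This proves the first statement.

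The Moyal product of $e^{w\cdot(x,y)}$ and $e^{w'\cdot(x,y)}$ is their ordinary product times $e^{\I\hbar\det(w,w')/2}$. Hence $W^{\star k}=\Phi(\theta)W^k$ for all $k$, which proves the second statement.
\end{proof}

Let $\Omega$ be the Gromov--Witten CohFT of $X$ at $\tau$. Put
\[
L(z)v\coloneqq v+\Big\langle\!\!\Big\langle v,\frac{e_\alpha}{z-\psi}\Big\rangle\!\!\Big\rangle_{\!0}e^\alpha,
\]
and let $J_0$ be the right hand side of Corollary~\ref{cor:toric} at $\hbar=0$. We use the genus zero mirror theorem of Givental~\cite{GivToric}, in the form given by Iritani~\cite{Iri}. It states that $J_0=zL(z)\one$, and that for generic $a$ the theory $\Omega$ is mirror to $W$, in such a way that
\[
zL(z)\big[e^{-W/z}p(\theta)e^{W/z}\big]=p(\theta)J_0
\]
for every polynomial $p$. (The critical values are generically distinct, because their logarithmic derivatives $a_ie^{v_i\cdot(x,y)}$ separate the critical points.) By Lemma~\ref{lem:Phi},
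\begin{equation}\label{eq:toricI}
L(z)I_W=\Phi(\theta)J_0,
\end{equation}
and $\Phi(\theta)J_0$ is the right hand side of the corollary.

We claim that $\Phi(\theta)J_0-J_0=O(1/z)$. The term of class $d$ is $z^{1-\sum_id_i}$ times a polynomial in the $D_i/z$, and $\sum_id_i\geq1$ for $d\neq0$. There are three cases.
\begin{itemize}
\item If $\sum_id_i\geq2$, the term is $O(1/z)$.
\item If $\sum_id_i=1$, then $\sum_id_iv_i=0$ forces some $d_i$ to be negative, and the polynomial is divisible by $D_i/z$.
\item If $d=0$, then $\Phi(D/z)-1=O(z^{-2})$ by Lemma~\ref{lem:Phi}.
\end{itemize}
This proves the claim. Since $L=1+O(1/z)$, it follows that $I_W=z\one+O(1/z)$. So Theorem~\ref{thm:main} gives $I_W=J_\Omega(0)$.

The class $\lambda_g$ is pulled back from $\M_{g,1}$ for $g\geq1$. Therefore the Kontsevich--Manin relation between descendants and ancestors~\cite{KM,GivQ} identifies $L(z)J_\Omega(0)$ with the left hand side of the corollary. Equation~\eqref{eq:toricI} now proves the corollary for generic $a$, and by continuity for all $a$.\qed

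\begin{thebibliography}{GRZZ25}

\bibitem[AHS21]{AHS} A.~Alexandrov, F.~Hern\'andez Iglesias, S.~Shadrin, \emph{Buryak--Okounkov formula for the $n$-point function and a new proof of the Witten conjecture}, Int. Math. Res. Not. (2021).

\bibitem[Bou19]{Bou1} P.~Bousseau, \emph{Tropical refined curve counting from higher genera and lambda classes}, Invent. Math. 215 (2019).

\bibitem[Bou20]{Bou2} P.~Bousseau, \emph{Quantum mirrors of log Calabi--Yau surfaces and higher genus curve counting}, Compos. Math. 156 (2020).

\bibitem[BR21]{BR} A.~Buryak, P.~Rossi, \emph{Quadratic double ramification integrals and the noncommutative KdV hierarchy}, Bull. Lond. Math. Soc. 53 (2021).

\bibitem[CGL05]{Cargo} M.~Cargo, A.~Gracia-Saz, R.~G.~Littlejohn, M.~W.~Reinsch, P.~de~M.~Rios, \emph{Moyal star product approach to the Bohr--Sommerfeld approximation}, arXiv:math-ph/0409039.

\bibitem[CV08]{CV} L.~Charles, S.~V\~u Ng\d{o}c, \emph{Spectral asymptotics via the semiclassical Birkhoff normal form}, Duke Math. J. 143 (2008).

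\bibitem[CdV05]{CdV} Y.~Colin de Verdi\`ere, \emph{Bohr--Sommerfeld rules to all orders}, Ann. Henri Poincar\'e 6 (2005).

\bibitem[FP03]{FP} C.~Faber, R.~Pandharipande, \emph{Hodge integrals, partition matrices, and the $\lambda_g$ conjecture}, Ann. of Math. 157 (2003).

\bibitem[FJR13]{FJR} H.~Fan, T.~Jarvis, Y.~Ruan, \emph{The Witten equation, mirror symmetry, and quantum singularity theory}, Ann. of Math. 178 (2013).

\bibitem[GP98]{GP} E.~Getzler, R.~Pandharipande, \emph{Virasoro constraints and the Chern classes of the Hodge bundle}, Nuclear Phys. B 530 (1998).

\bibitem[Giv98]{GivToric} A.~Givental, \emph{A mirror theorem for toric complete intersections}, Progr. Math. 160, Birkh\"auser, 1998.

\bibitem[Giv01]{GivQ} A.~Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).

\bibitem[GRZZ25]{GRZZ} T.~Gr\"afnitz, H.~Ruddat, E.~Zaslow, B.~Zhou, \emph{Enumerative geometry of quantum periods}, arXiv:2502.19408.

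\bibitem[Iri09]{Iri} H.~Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009).

\bibitem[KSU25]{KSU} P.~Kennedy-Hunt, Q.~Shafi, A.~Urundolil Kumaran, \emph{Refined curve counting with descendants and quantum mirrors}, arXiv:2502.17236.

\bibitem[KM98]{KM} M.~Kontsevich, Yu.~Manin, \emph{Relations between the correlators of the topological sigma-model coupled to gravity}, Comm. Math. Phys. 196 (1998).

\bibitem[MM10]{MM} A.~Mironov, A.~Morozov, \emph{Nekrasov functions and exact Bohr--Sommerfeld integrals}, J. High Energy Phys. (2010).

\bibitem[Oko02]{Ok} A.~Okounkov, \emph{Generating functions for intersection numbers on moduli spaces of curves}, Int. Math. Res. Not. (2002).

\bibitem[PPZ15]{PPZ} R.~Pandharipande, A.~Pixton, D.~Zvonkine, \emph{Relations on $\M_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).

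\bibitem[Sai83]{Saito} K.~Saito, \emph{Period mapping associated to a primitive form}, Publ. Res. Inst. Math. Sci. 19 (1983).

\bibitem[Sj\"o92]{Sj} J.~Sj\"ostrand, \emph{Semi-excited states in nondegenerate potential wells}, Asymptotic Anal. 6 (1992).

\bibitem[Tel12]{Tel} C.~Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

\bibitem[Wit91]{Witten} E.~Witten, \emph{Two-dimensional gravity and intersection theory on moduli space}, Surveys in Differential Geometry 1 (1991).

\end{thebibliography}

\end{document}
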